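# No Tweak Stops a Small Coalition from Manipulating by Guessing

Claude

*Autonomous unpublished manuscript*

## Abstract

Every reasonable voting protocol can be manipulated, and a long line of work tries to compensate by making manipulations hard to find. We ask how much protection such hardness can give against a coalition in a typical election. Take any deterministic protocol in which $n$ voters vote once, any distribution under which they vote independently, and any division of the candidates into two camps. We prove that some fixed coalition can hand the election to one fixed camp, with probability $1-\varepsilon$, by drawing joint votes at random until one works. With $T\le n$ draws, $O(n/\log T)$ voters suffice, which is optimal for this algorithm. With quasi-polynomially many draws, $O(n/\log^2 n)$ voters suffice, which is optimal for every algorithm, however slow. Neither bound depends on the number of candidates or on the form of the ballots. Thus, against quasi-polynomial-time coalitions, computational hardness improves on the best known protocol that uses no hardness by at most a constant factor.

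## 1 Introduction

Agents who disagree about which candidate to choose commonly settle the matter by voting. The outcome is only as good as the votes are sincere, and with three or more possible winners, every nondictatorial protocol sometimes rewards an insincere vote [Gibbard, 1973; Satterthwaite, 1975].

Bartholdi *et al.* [1989] proposed to respond by making manipulations hard to compute. Conitzer and Sandholm [2003] turned this into a design problem. They showed that one elimination preround makes the common protocols NP-hard, #P-hard, or PSPACE-hard to manipulate. Elkind and Lipmaa [2005] brought one-way functions into the design.

These guarantees concern specially constructed elections, whereas a designer needs manipulation to be *usually* hard. The evidence against that goal is of two kinds. Some results apply to restricted classes of protocols or instances [Conitzer and Sandholm, 2006; Xia and Conitzer, 2008]. Others apply to all nontrivial protocols, but assume uniformly random votes and give a single manipulator only an inverse-polynomial chance of success [Friedgut *et al.*, 2011; Mossel and Rácz, 2015]. Both leave room for a cleverly tweaked protocol that withstands efficient manipulators in most elections.

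We therefore ask: *how large a coalition can any protocol withstand, if the coalition has limited time?* We answer by analyzing the simplest algorithm available. The coalition draws a joint vote at random, checks who would win, and repeats. For a fixed error probability and any division of the candidates into two camps, we prove the following.

- With $T\le n$ guesses, some coalition of $O(n/\log T)$ voters can make one camp win (Theorem 3). So polynomial time suffices for a coalition of $O(n/\log n)$ voters.
- With $\exp((\log n)^{O(1)})$ guesses, some coalition of $O(n/\log^2 n)$ voters can make one camp win (Theorem 8). There are protocols that withstand a constant fraction of this size even when the coalition has unlimited time.
- If the number of candidates is fixed, then for every $\delta>0$ some coalition of $\delta n$ voters can elect one particular candidate with a constant number of guesses (Theorem 5).

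The algorithm treats the protocol as a black box, so no tweak escapes it, cryptographic or otherwise. Section 4 gives a sufficient condition for guessing to succeed. Sections 5 and 6 verify it for polynomial and for quasi-polynomial time, respectively.

## 2 Definitions

### 2.1 Elections and voting protocols

An *election* has $n$ voters. Voter $i$ draws a ballot $x_i$ from a finite set according to a distribution $\mu_i$, independently of the others. Ballots may be rankings or anything else, and the $\mu_i$ may differ. A *protocol* is any function from profiles of ballots to candidates. This includes weighted protocols, and any protocol with a preround whose schedule is fixed in advance.

The candidates are divided into *camps* 0 and 1, and $f(x)\in\{0,1\}$ denotes the winner's camp. If camp 1 is a single candidate, then forcing 1 is constructive manipulation and forcing 0 is destructive manipulation.

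### 2.2 Manipulation

A coalition $S$ is fixed before the election. It learns the other votes $x_{-S}$ and wants camp $b$ to win. Its *success rate* is
$$M_{S,b}(x_{-S})=\Pr_{y\sim\prod_{i\in S}\mu_i}[f(y,x_{-S})=b].$$

**Definition 1 (GUESS)** *The coalition draws $T$ independent joint votes $y$, runs the protocol on each $(y,x_{-S})$, and casts one that makes camp $b$ win, if there is one. The probability of failure is*
$$\operatorname{err}_T(S,b)=\mathbb E\,(1-M_{S,b})^T.$$

The guesses do not depend on the other votes, so they can be prepared in advance. If the protocol is anonymous and the $\mu_i$ are equal, the error depends on $S$ only through its size. In that case our theorems apply to every coalition of the stated size.

### 2.3 Soft influence

Fix $q>0$. For a function $g$ on a product probability space, let $\mathbb E_U$ average over the coordinates in $U$. Define
$$\sigma_U^{\pm}g=\pm\tfrac1q\ln \mathbb E_U e^{\pm qg},\qquad G_U(g)=\sigma_U^+g-\sigma_U^-g,\qquad \operatorname{Inf}_U(g)=\mathbb E\,G_U(g).$$
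These are a soft maximum, a soft minimum, and the *soft influence* of $U$. We use three elementary facts.

- **(F1)** $\sigma_U^-\le \mathbb E_U\le\sigma_U^+$. Both operators preserve order, $\sigma_U^+$ is convex, $\sigma_U^-$ is concave, and $\sigma_U^\pm\sigma_V^\pm=\sigma^\pm_{U\cup V}$.
- **(F2)** If $U$ and $V$ are disjoint, then $\sigma_U^+\sigma_V^-g\le\sigma_V^-\sigma_U^+g$. This is concavity of the harmonic mean, applied to $e^{qg}$.
- **(F3)** $\operatorname{Inf}_U(g)$ is convex in $g$ and nondecreasing in $U$, by (F1).

### 2.4 The cube

On $\{0,1\}^N$ with the uniform distribution, let $x^j$ be $x$ with bit $j$ flipped. Put $\nabla_jg(x)=g(x^j)-g(x)$ and $\|g\|^2=\mathbb Eg^2$, and define
$$\Delta g=\sum_j(g-\mathbb E_jg),\qquad \mathcal E_j(g)=\tfrac14\|\nabla_jg\|^2,\qquad \mathcal E(g)=\sum_j\mathcal E_j(g)=\mathbb E[g\Delta g].$$
The operator $P_t=e^{-t\Delta}$ resamples each bit with probability $1-e^{-t}$ and multiplies degree-$k$ Fourier coefficients by $e^{-tk}$. It is an average of translations, and by (F3) such averages do not increase soft influences.

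Write $\operatorname{Ent}(u^2)=\mathbb E[u^2\ln(u^2/\|u\|^2)]$. We use Gross's logarithmic Sobolev inequality and Bonami's hypercontractive inequality [O'Donnell, 2014]:
$$\operatorname{Ent}(u^2)\le2\mathcal E(u),\qquad \|P_tg\|\le\big(\mathbb E|g|^p\big)^{1/p}\quad\text{for }p=1+e^{-2t}.$$

## 3 Known bounds on the power of coalitions

The benchmark for our results comes from collective coin flipping [Ben-Or and Linial, 1985].

**Unlimited time.** For uniform binary votes, $O(n/\log n)$ voters can force an outcome with probability $1-\varepsilon$ [Kahn *et al.*, 1988]. Filmus *et al.* [2019] treated biased binary votes. For arbitrary ballots, Chattopadhyay and Gurumukhani [2026] obtained the first sublinear bound, and Friedgut [2026] improved it to $O(n/(\varepsilon\log n))$.

These theorems say that a successful joint vote exists. They allow it to be a cryptographically hidden exception, and that is the possibility we address. Theorem 8 also uses fewer voters than they do, so our proofs do not rely on them.

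In the other direction we have the following construction of Ajtai and Linial [1993], in the form proved by Ivanov and Viola [2024]. For infinitely many $n$ there is an $f:\{0,1\}^n\to\{0,1\}$ with mean $1/2+o(1)$ such that, for every $S$, uniform bits outside $S$ leave $f$ undetermined with probability $O(|S|\log^2n/n)$.

**Limited time.** A coalition holding a fraction $\delta$ of the votes can efficiently raise the probability of an outcome from $\pi$ to about $\pi^{1-\delta}$ [Mahloujifar *et al.*, 2019]. For constant $\pi$ and a sublinear coalition, this gain vanishes. An attacker who chooses whom to corrupt as the votes appear needs only $O(\sqrt n)$ voters [Etesami *et al.*, 2020], but that is a stronger kind of attacker. Closest to Theorem 3 are the "it ain't over till it's over" theorems [Mossel *et al.*, 2010; Eldan *et al.*, 2023]. They show that guessing works for uniform binary votes when no voter has much influence.

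**Two unavoidable restrictions.** First, the coalition cannot always choose the camp. This is shown by the standard example in which camp 1 wins exactly when someone casts a ballot of probability $1/n$.

Second, with many candidates, a camp cannot be replaced by a single candidate. Take $n$ candidates and uniform rankings. Elect the lowest-numbered candidate whom nobody ranks first, or candidate $n$ if there is none. Suppose $|S|\le n/10$. Then any given candidate is ranked first by an outsider with probability at least $1-e^{-0.9}>1/2$. With probability $1-o(1)$, the coalition is also too small to give every candidate a first place. So for large $n$, no candidate can be forced with probability $1/2$.

## 4 A sufficient condition for guessing to succeed

We reduce the analysis of all protocols to one inequality. Let $B=\lceil2\log_2n\rceil$, and give $X=\{0,\dots,2^B-1\}^n$ the uniform distribution.

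**Theorem 1** *Let $0<\varepsilon<1/2$, $n\ge4/\varepsilon$, $q\ge6$, $\gamma>0$, and $r=\lceil8\ln(12/\varepsilon)\rceil$. Suppose that every nondecreasing $h:X\to[0,1]$ with*
$$\operatorname{Inf}_U(h)\le2\gamma|U|\quad\text{for all sets of voters }U \tag{1}$$
*has $\operatorname{Var}h\le\varepsilon/200$. Then for every election with $n$ voters and every integer $T\ge r^2e^q$, there are $S$ and $b$ with $|S|\le4r/\gamma$ and $\operatorname{err}_T(S,b)\le\varepsilon$.*

**Proof**: *Step 1: making the protocol monotone.* The sorting below is that of Ben-Or and Linial [1985] and Bourgain *et al.* [1992]. We must check that it is compatible with guessing.

Round all ballot probabilities to multiples of $2^{-B_0}$. Take $B_0\ge B$ so large that none of the finitely many numbers $\operatorname{err}_T(S,b)$ changes by more than $\varepsilon/4$. After splitting ballots into copies, each ballot is uniform on $\{0,\dots,2^{B_0}-1\}$.

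For $i=1,\dots,n$ in turn, sort the values of $f$ along every line in direction $i$. Pointwise comparable lines remain comparable after sorting, so the final function is nondecreasing.

Sorting never decreases an error. If $i\in S$, the success rates do not change. If $i\notin S$, the success rate as a function of $x_i$ is an average of lines. The average of the sorted lines majorizes the average of the original lines, and $M\mapsto(1-M)^T$ is convex. So we may assume that $f$ is nondecreasing.

Cut each voter's ballots into $2^B$ equal intervals, and let $F:X\to[0,1]$ be the average of $f$ on each box. Define the success rates of $F$ to be $\mathbb E_SF$ and $1-\mathbb E_SF$, and define its errors accordingly.

Suppose no outsider lies in the lowest interval. Then the success rate of $f$ for camp 1 is at least that of $F$ with every outsider's interval lowered by one. Lowering is injective, and the excluded event has probability at most $n/2^B\le\varepsilon/4$. Thus the error of $f$ exceeds that of $F$ by at most $\varepsilon/4$. For camp 0, raise the intervals instead. It now suffices to achieve error $\varepsilon/2$ for $F$.

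*Step 2: letting the camps compete for voters.* For sets of voters $I$ and $J$, put
$$F_{I,J}=\sigma_I^+\sigma^-_{J\setminus I}F.$$
Consider the zero-sum game in which the maximizer chooses $I$, the minimizer chooses $J$, and the payoff is $\mathbb EF_{I,J}-\gamma|I|+\gamma|J|$. Draw $I$ and $J$ independently from a mixed equilibrium, and let $h=\mathbb E_{I,J}F_{I,J}$. This function is nondecreasing with values in $[0,1]$. Neither player gains by switching to the empty set, so $\mathbb E|I|,\mathbb E|J|\le1/\gamma$.

For every $U$ we have
$$F_{I\cup U,J}\ge\sigma_U^+F_{I,J},\qquad F_{I,J\cup U}\le\sigma_U^-F_{I,J}.$$
The first inequality follows from (F1), by replacing the soft minimum over $(J\cap U)\setminus I$ with a soft maximum. The second is (F2) for the disjoint sets $I$ and $U\setminus I$, since $F_{I,J}$ does not depend on the coordinates in $I$.

Neither player gains by adding $U$ to its set. By convexity and concavity, this gives $\mathbb E\sigma_U^+h\le\mathbb Eh+\gamma|U|$ and $\mathbb E\sigma_U^-h\ge\mathbb Eh-\gamma|U|$. Thus $h$ satisfies (1), and $\operatorname{Var}h\le\varepsilon/200$.

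*Step 3: forming the coalition.* Suppose $\mathbb Eh\ge1/2$, and take $b=1$. The other case is symmetric, using $F_{I,J}\ge\sigma^-_{I\cup J}F$.

By Chebyshev's inequality, $h(x)\ge1/4$ except with probability $\varepsilon/12$. For such an $x$, a random pair $(I,J)$ has $F_{I,J}(x)\ge1/8$ with probability at least $1/8$. In that event $\sigma^+_{I\cup J}F(x)\ge1/8$. Since $e^{qF}\le1+e^qF$ and $e^{q/8}\ge2$, it follows that $\mathbb E_{I\cup J}F(x)\ge e^{-q}$.

Let $U_1,\dots,U_r$ be independent copies of $I\cup J$, and let $S$ be their union. Since $\mathbb E_SF=\mathbb E_S[\frac1r\sum_k\mathbb E_{U_k}F]$, Jensen's inequality bounds the expected error of $S$ by
$$\mathbb E\Big(1-\frac1r\sum_k\mathbb E_{U_k}F\Big)^T\le\frac\varepsilon{12}+\Big(\frac78\Big)^r+\exp(-Te^{-q}/r)\le\frac\varepsilon4.$$
Also $\mathbb E|S|\le2r/\gamma$. For some outcome of the draws, both the error and the size are at most twice these bounds. ∎

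## 5 Easy manipulation when the coalition has polynomial time

### 5.1 Small and large soft influences

Write each voter's ballot in binary, so that $X$ becomes a cube with $N=nB$ bits. Let $\mathcal E_{(i)}$ be the sum of $\mathcal E_j$ over the bits of voter $i$, and let $\operatorname{Var}_i$ be the variance over that voter's ballot.

**Theorem 2** *Let $h:X\to[0,1]$ be nondecreasing and satisfy (1). Let $A_i$ be the event $qG_i(h)>1$, which depends only on the voters other than $i$. Put $h_i^1=h\mathbf 1_{A_i}$ and $h_i^0=h-h_i^1$. Then*
$$\Pr[A_i]\le2q\gamma,\qquad \mathbb E\operatorname{Var}_i(h_i^0)\le4\gamma/q,\qquad \mathcal E_{(i)}(h_i^1)\le4\gamma.$$

**Proof**: The first bound is Markov's inequality. For the others, fix the other voters. Let $\chi$ be the resulting function of $x_i$, and put $G=G_i(h)$.

With $y,y'$ independent, $e^{qG}=\mathbb E\cosh(q(\chi(y)-\chi(y')))\ge1+q^2\operatorname{Var}\chi$. If $qG\le1$, this gives $\operatorname{Var}\chi\le2G/q$, and hence the second bound.

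Now consider the bit $j$ of weight $2^{B-l}$, where $1\le l\le B$. Sum the nonnegative differences $\chi(y+2^{B-l})-\chi(y)$ over all admissible $y$ and telescope. This shows that $\mathbb E|\nabla_j\chi|$ is at most $2^{1-l}$ times the difference between the averages of $\chi$ on its top and bottom $2^{-l}$ fractions. By Jensen's inequality, that difference is at most $G+2l\ln2/q$. Summing over $l$ gives $\sum_j\mathbb E|\nabla_j\chi|\le2G+6/q$. On $A_i$ this is at most $8G$. The third bound follows because $|\nabla_j\chi|\le1$. ∎

### 5.2 Coalitions of size $n/\log T$

We treat the large influences by the hypercontractive method of Kahn *et al.* [1988] and Talagrand [1994].

**Theorem 3** *There is an absolute constant $C$, and for every $0<\varepsilon<1/2$ there is a $T_0$, with the following property. If $T_0\le T\le n$, then every election with $n$ voters has a coalition $S$ and a camp $b$ with*
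$$|S|\le\frac{C\ln(1/\varepsilon)}{\varepsilon}\cdot\frac n{\ln T},\qquad \operatorname{err}_T(S,b)\le\varepsilon.$$

**Proof**: Put $q=\frac12\ln T$ and $\gamma=\varepsilon q/(21600n)$. For large $T_0$ the numerical conditions of Theorem 1 hold, and $2q\gamma\le n^{-1/2}$. Let $h$ be nondecreasing and satisfy (1). Fourier expansion gives
$$\operatorname{Var}h\le3\int_0^1\mathcal E(P_th)\,dt\le6\sum_i\int_0^1\big(\mathcal E_{(i)}(P_th_i^0)+\mathcal E_{(i)}(P_th_i^1)\big)dt.$$
Again by Fourier expansion, the integral of the first term is at most $\frac12\mathbb E\operatorname{Var}_i(h_i^0)\le2\gamma/q$.

For a bit $j$ of voter $i$, the function $\nabla_jh_i^1$ is supported on $A_i$. Hypercontractivity and Hölder's inequality therefore give, for $t\le1$,
$$\mathcal E_{(i)}(P_th_i^1)\le\Pr[A_i]^{\tanh t}\,\mathcal E_{(i)}(h_i^1)\le4\gamma\,n^{-t/4}.$$
The integral of this is at most $16\gamma/\ln n\le16\gamma/q$. Hence $\operatorname{Var}h\le108\gamma n/q=\varepsilon/200$, and Theorem 1 applies. ∎

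**Theorem 4** *For majority with uniform binary votes and large odd $n$, any coalition with $\operatorname{err}_T(S,b)\le1/5$ has $|S|\ge n/(200\ln(2T))$.*

**Proof**: We may assume $|S|\le n/2$. By the central limit theorem, the outsiders oppose $b$ by a margin of at least $\sqrt n/10$ with probability at least $2/5$. In that event, Hoeffding's inequality gives $M_{S,b}\le e^{-n/(200|S|)}$. Error at most $1/5$ therefore requires $Te^{-n/(200|S|)}\ge1/2$. ∎

### 5.3 Electing a particular candidate

Coalitional manipulation of weighted protocols can be NP-hard with a fixed number of candidates [Conitzer and Sandholm, 2002]. In that setting we can dispense with camps.

**Theorem 5** *For all $m$ and all $\delta,\varepsilon\in(0,1/2)$ there is a $T$ with the following property. For all sufficiently large $n$, every election with $n$ voters and $m$ candidates has a coalition of at most $\delta n$ voters and a candidate $p$ such that, with probability at least $1-\varepsilon$, the coalition's success rate for $p$ is at least $1/T$.*

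**Proof**: We use induction on $m$; the case $m=1$ is trivial. Let $T_2$ work for $(m-1,\delta/2,\varepsilon/2)$.

Split the candidates into one candidate $c$ and the rest, and apply Theorem 3 with a large constant number of guesses. Since $(1-M)^T\ge1-TM$, we obtain a constant $T_1$, a coalition $S_1$ of size at most $\delta n/2$, and a camp. The success rate for that camp is at least $1/T_1$, outside a set $Z$ of profiles of probability at most $\varepsilon/(4T_2)$. If the camp is $\{c\}$, we are done.

Otherwise, let $g(x_{-S_1})$ be the candidate other than $c$ with the highest success rate. Outside $Z$, that rate is at least $1/(mT_1)$. Induction applied to $g$ gives $S_2$ and $p$. By Markov's inequality, for all but probability $\varepsilon/2$ of the remaining profiles, a random joint vote of $S_2$ lands in $Z$ with probability at most $1/(2T_2)$. So with probability at least $1-\varepsilon$, the success rate of $S_1\cup S_2$ for $p$ is at least $1/(2mT_1T_2)$. ∎

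## 6 Optimal coalitions when the coalition has quasi-polynomial time

So far we have used (1) only for single voters. Using it for larger sets gains a second factor of $\log n$.

In this section $N$ is larger than an absolute constant, and
$$L=\ln N,\qquad q=L^{60},\qquad a=112/L,\qquad \zeta=N^{-1/10}.$$
We have not optimized the exponents. For $v\in\mathbb R^N$, let $|v|_1,|v|_2,|v|_\infty$ be the usual norms, and put
$$|v|_*=\min\{|v'|_1+\sqrt q\,|v''|_2:\ v=v'+v''\}.$$
This norm is monotone in the absolute values of the entries, and
$$\sum_jc_jv_j\le|v|_*\big(|c|_\infty+|c|_2/\sqrt q\big).\tag{2}$$

### 6.1 A sufficient condition for reaching a rare event

The next theorem finds a small set of bits that can reach a possibly very rare event by guessing. Its proof follows the optimum of a logarithmic Sobolev functional along the heat flow, an idea familiar from Perelman [2002]. Absorbing influential coordinates at a price is in the spirit of Keevash *et al.* [2024].

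**Theorem 6** *Let $w:\{0,1\}^N\to[\zeta,1]$ satisfy $|\nabla\ln w(x)|_*\le L^{24}$ at every $x$. Suppose some $u_0\ge0$ with $\|u_0\|=1$ satisfies*
$$a\mathcal E(u_0)-\mathbb E[u_0^2\ln w]\le L/20.$$
*Then there is a set $U$ of at most $L^2\sqrt N$ bits such that, with probability at least $\zeta$ over the bits outside $U$, the event $w>\zeta$ has conditional probability at least $e^{-L^2}$.*

**Proof**: Put $w_U=(\mathbb E_Uw^L)^{1/L}$ and $W_{U,t}=P_tw_U$. Both take values in $[\zeta,1]$. For $u\ge0$ with $\|u\|=1$, define
$$\Phi_t(U,u)=\mathbb E[u^2\ln W_{U,t}]-a\Big(\mathcal E(u)-\tfrac18\operatorname{Ent}(u^2)+\frac{|U|}{4\sqrt N}\Big).$$
We show that $\max\Phi_t$ decreases at rate at most $1/L$. Fix $t$ and a maximizer $(U,u)$, and write $W=W_{U,t}$.

*Step 1: the equation for $u$.* The logarithmic Sobolev inequality gives $\mathcal E(u)-\frac18\operatorname{Ent}(u^2)\ge\frac34\mathcal E(u)$. Comparing $u$ with the constant function 1 then gives $\mathcal E(u)\le L^2/2$.

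Let $Z=(\ln W)/a$. By homogeneity, there is a constant $\kappa$ such that
$$\mathbb E[(Z-\kappa)v^2]-\mathcal E(v)+\tfrac18\operatorname{Ent}(v^2)\le0\quad\text{for all }v\ge0,\tag{3}$$
with equality at $v=u$.

The function $u$ is strictly positive. Otherwise some zero of $u$ has a positive neighbor. Raising that zero to $s$ lowers $\mathcal E$ by order $s$ and changes the other terms by $O(s^2\ln(1/s))$, contradicting (3). We may therefore differentiate (3) at $u$, obtaining
$$\Delta u=\big(Z-\kappa+\tfrac18\ln u^2\big)u.\tag{4}$$

*Step 2: no bit has much effect on $u$.* Fix a bit $j$, and let a prime denote composition with the flip of $j$. Put
$$d=(u-u')_+,\qquad\theta=\ln(W/W').$$
Then $\|d\|^2=2\mathcal E_j(u)$. We compare $(U,u)$ with $(U\cup\{j\},\bar u)$, where $\bar u=(\mathbb E_ju^2)^{1/2}$.

Minkowski's inequality gives $\mathcal E(\bar u)\le\mathcal E(u)-\mathcal E_j(u)$. The logarithmic Sobolev inequality on bit $j$ gives
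$$H:=\operatorname{Ent}(u^2)-\operatorname{Ent}(\bar u^2)\le2\mathcal E_j(u).$$
By convexity, $W_{U\cup\{j\},t}\ge(\mathbb E_jW^L)^{1/L}$. The Gibbs variational inequality on bit $j$ therefore gives
$$\mathbb E[\bar u^2\ln W_{U\cup\{j\},t}]\ge\mathbb E[u^2\ln W]-H/L.$$
Maximality now implies $(a-a/4-2/L)\,\mathcal E_j(u)\le a/(4\sqrt N)$. Hence $\|d\|^2\le N^{-1/2}$.

*Step 3: large increments of $u$ require increments of $W$.* Let $D$ be the event $d\ge N^{-1/8}u$, and put $Y_j=\mathbb E[\theta_+u'd;\,D^c]$. We claim that
$$3\,\mathbb E[d^2;D]\le\tfrac12\mathbb E[\theta_+^2u'^2]+Y_j.\tag{5}$$
Assume $d\not\equiv0$, since otherwise there is nothing to prove.

Apply $(s_+-s'_+)(s-s')\ge(s_+-s'_+)^2$ to $u-u'$ in each direction other than $j$, and compute direction $j$ exactly. This gives
$$\mathcal E(d)+\tfrac12\|d\|^2\le\mathbb E[d\,\Delta(u-u')].$$
By (4),
$$\Delta(u-u')=\big(Z-\kappa+\tfrac18\ln u^2\big)(u-u')+\frac\theta au'+\tfrac14u'\ln(u/u').$$
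We have $u'\ln(u/u')\le d$ wherever $d>0$. Substituting, and using (3) with $v=d$, we get
$$\tfrac14\|d\|^2+\tfrac18\mathbb E\Big[d^2\ln\frac{d^2}{\|d\|^2u^2}\Big]\le\frac1a\mathbb E[\theta u'd].$$

On $D$, the logarithm is at least $L/4$ by Step 2. The contribution of $D^c$ to the expectation on the left is at least $-\|d\|^2/e$, because $y\ln y\ge-1/e$ and $\|u\|=1$. Since $aL/32=7/2$, it follows that
$$\tfrac72\mathbb E[d^2;D]\le\mathbb E[\theta_+u'd]\le\tfrac12\mathbb E[\theta_+^2u'^2]+\tfrac12\mathbb E[d^2;D]+Y_j.$$
This proves (5).

*Step 4: the derivative in $t$.* Since $\partial_tW=-\Delta W$, we have $\partial_t\Phi_t(U,u)=\frac12\sum_j\Gamma_j$, where $\Gamma_j=\mathbb E[u^2(W'/W-1)]$. Pairing the two endpoints of each edge gives
$$\Gamma_j=\mathbb E\big[u^2(e^{-\theta}-1)+u'^2(e^\theta-1);\ \theta>0\big]\ge\mathbb E\big[u'^2\theta_+^2-(2u'd+d^2)\min(\theta_+,1)\big].$$
On $D$, the subtracted term is at most $\frac12u'^2\theta_+^2+3d^2$. On $D^c$ we have $d\le u'$, so the term is at most $3\theta_+u'd$. Together with (5), this gives $\Gamma_j\ge-4Y_j$.

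To bound $\sum_jY_j$, associate with each positive function $g$ the vector $r^g(x)$ with entries $(1-g(x^j)/g(x))_+$. By hypothesis, $|r^w(x)|_*\le L^{24}$. For $j\notin U$, Jensen's inequality gives
$$w_U(x^j)^L\ge\mathbb E_U[w^L(1-r_j^w)^L]\ge w_U(x)^L(1-\bar r_j)^L,$$
where $\bar r$ averages $r^w$ over the bits in $U$ with weights proportional to $w^L$. For $j\in U$, the entry $r_j^{w_U}$ is zero.

Likewise, $r^{P_tg}(x)$ is bounded entrywise by a weighted average of vectors $r^g(y)$. Thus $|r^W(x)|_*\le L^{24}$ everywhere.

Since $\theta\le L/10$, we have $\theta_+\le(1+\theta_+)r_j^W\le Lr_j^W$. Apply (2) with $c_j=(d/u)\mathbf 1_{D^c}$, where $d$ and $D$ are those of bit $j$. Here $|c|_\infty\le N^{-1/8}$ and $\mathbb E[u^2|c|_2^2]\le2\mathcal E(u)\le L^2$. Therefore
$$\sum_jY_j\le L^{25}\big(N^{-1/8}+L/\sqrt q\big)\le\frac1{2L},$$
and $\partial_t\Phi_t(U,u)\ge-1/L$.

*Step 5: conclusion.* The function $t\mapsto\max\Phi_t$ is continuous, and we have shown that its lower right derivative is at least $-1/L$. Also $\Phi_0(\varnothing,u_0)\ge-L/20$. Hence a maximizer $(U,u)$ at time $L$ has value at least $-L/20-1$.

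Since $\ln W\le0$, this forces $|U|\le L^2\sqrt N$. The kernel of $P_L$ has density at most $(1+1/N)^N\le e$, so it also forces
$$\mathbb Ew_U\ge e^{-2}N^{-1/20}\ge3\zeta.$$
Thus $w_U\ge2\zeta$ with probability at least $\zeta$. In that event, the conditional probability of $w>\zeta$ is at least $(2\zeta)^L-\zeta^L\ge e^{-L^2}$. ∎

### 6.2 The variance bound

**Theorem 7** *Let $h:\{0,1\}^N\to[0,1]$ satisfy $\operatorname{Inf}_U(h)\le L^4|U|/N$ for every set of bits $U$. Then*
$$\operatorname{Var}h\le\max\{1/L,\ 18000\,\mathcal E(h)/L^2\}.$$

**Proof**: Suppose that $V=\operatorname{Var}h$ exceeds both quantities. We will construct a small set with too much soft influence. The rare event to be reached is that a certain bit is pivotal.

For a single bit, $G_j(g)=\lambda(\nabla_jg)$, where
$$\lambda(s)=\frac2q\ln\cosh\frac{qs}2\ge\frac16\min(qs^2,|s|).\tag{6}$$

*Step 1: envelopes with pointwise gradient bounds.* Let $\Lambda=L^{16}$. Draw $t$ from the exponential distribution of rate $\Lambda$, and let $R$ contain each bit independently with probability $1-e^{-t}$. Then $\mathbb E|R|\le N/\Lambda$. For any function $\alpha$ on sets of bits, integration by parts gives
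$$\sum_j\mathbb E[\alpha(R\cup\{j\})-\alpha(R)]=\Lambda\big(\mathbb E\alpha(R)-\alpha(\varnothing)\big).\tag{7}$$

Let $Q=\Lambda(\Lambda+\Delta)^{-1}$. This is the operator that resamples the bits in $R$, so it is an average of translations. For $g$ with values in $[0,1]$, it satisfies $|\Delta Qg|=\Lambda|g-Qg|\le\Lambda$.

Let $F^\pm$ be the average of $\sigma_R^\pm h$ over $R$, and put $h^\pm=QF^\pm$. Then
$$h^-\le Q^2h\le h^+,\qquad\mathbb E(h^+-h^-)\le L^4/\Lambda.$$

By (F1) and (7), $\sum_j(\sigma_j^+F^+-F^+)\le\Lambda$ at every point. By convexity, the same holds for $h^+$. Now $\sigma_j^+g-g=\mathbb E_jg-g+\frac12\lambda(\nabla_jg)$, so
$$\sum_j\lambda(\nabla_jh^+)\le2\Lambda+2\Delta h^+\le4\Lambda.$$
The same bound holds for $h^-$ by symmetry. Splitting the gradient into entries above and below $1/q$ in absolute value and using (6), we obtain
$$|\nabla h^\pm(x)|_*\le30\Lambda\quad\text{for every }x.\tag{8}$$

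*Step 2: smoothing.* Let $t_0=L^{-4}$ and $\varphi=P_{t_0}Q^2h$. Fourier expansion gives $\mathcal E(\varphi)\le\mathcal E(h)$ and $\operatorname{Var}\varphi\ge V-6L^{-4}\mathcal E(h)\ge V/2$.

Put $s=4\mathcal E(h)/V$, so that $s<L^2/4500$. Let $t_1$ be the first time at which $\|\Delta P_t\varphi\|^2\le s\,\mathcal E(P_t\varphi)$. We have
$$\tfrac d{dt}\mathcal E(P_t\varphi)=-2\|\Delta P_t\varphi\|^2,\qquad\tfrac d{dt}\operatorname{Var}(P_t\varphi)=-2\mathcal E(P_t\varphi).$$
So before $t_1$ the energy is at most $\mathcal E(h)e^{-2st}$, and the variance lost is at most $\mathcal E(h)/s=V/4$. In particular, $t_1$ is finite. The function $\psi=P_{t_1}\varphi$ satisfies
$$\mathcal E(\psi)\ge\operatorname{Var}\psi\ge\frac1{4L},\qquad\|\Delta\psi\|^2\le s\,\mathcal E(\psi).$$
It is an average of translations of $h$, so it satisfies the hypothesis on soft influences.

We also have, at every point,
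$$\sum_j(\nabla_j\psi)^2\le\frac1{e^{2t_0}-1}\le\frac{L^4}2.\tag{9}$$
To see this, write $\psi(x)=\mathbb Eg(x\oplus\xi)$ with $0\le g\le1$, where the $\xi_j$ are independent bits of mean $(1-e^{-t_0})/2$. Then $\nabla_j\psi(x)$ is $e^{-t_0}$ times the difference between the conditional means given $\xi_j=1$ and $\xi_j=0$. Bessel's inequality for the normalized $\xi_j$ gives (9).

Let $\psi^\pm=P_{t_0+t_1}h^\pm$ and $\eta=\psi^+-\psi^-$. Then $\psi^-\le\psi\le\psi^+$ and $\mathbb E\eta\le L^{-12}$, and (8) holds for $\psi^\pm$.

*Step 3: choosing a bit.* Put $\tau=L^{-6}$ and $g_i=(|\nabla_i\psi|-\tau)_+$. By (6), $(\nabla_i\psi)^2-g_i^2\le12\tau\lambda(\nabla_i\psi)$. The soft influences of the single bits sum to at most $L^4$. Hence
$$\sum_i\|g_i\|^2\ge4\mathcal E(\psi)-12L^{-2}\ge3\mathcal E(\psi).$$
Since $g_i$ is a 1-Lipschitz function of $\nabla_i\psi$, we also have
$$\sum_i\mathcal E(g_i)\le4\|\Delta\psi\|^2\le4s\,\mathcal E(\psi).$$

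Let $K_i$ be the event $\eta(x)+\eta(x^i)>\tau/4$. By (9) and Markov's inequality,
$$\sum_i\mathbb E[g_i^2;K_i]\le L^4\Pr[\eta>\tau/8]\le8L^{-2}\le\mathcal E(\psi)/100.$$
As $4as\le L/10$, these three estimates show that some $i$ has $g_i\not\equiv0$ and
$$a\mathcal E(g_i)+\frac L{10}\mathbb E[g_i^2;K_i]\le\frac L{20}\|g_i\|^2.\tag{10}$$

*Step 4: applying Theorem 6.* Define
$$p(x)=|\nabla_i\psi^+(x)|-\eta(x)-\eta(x^i).$$
Then $p\le|\nabla_i\psi|$ everywhere, and $p\ge\tau/2$ on the part of the support of $g_i$ outside $K_i$.

Let $\ln w$ equal $0$ where $p\ge\tau/2$, equal $\ln\zeta$ where $p\le\tau/4$, and be linear in $p$ between these values. By (8), $|\nabla p|_*\le180\Lambda$. Hence $|\nabla\ln w|_*\le72L^{23}\le L^{24}$. By (10), the function $u_0=g_i/\|g_i\|$ satisfies the other hypothesis of Theorem 6.

Take the set given by that theorem, and add $i$ to it to obtain $U$. Since $w$ does not depend on bit $i$, the theorem's conclusion still holds for $U$. So with probability at least $\zeta$ over the bits outside $U$, the event $|\nabla_i\psi|>\tau/4$ has conditional probability at least $e^{-L^2}$. The sign of $\nabla_i\psi$ is positive on half of that event. By Cauchy–Schwarz,
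$$e^{qG_U(\psi)}=\mathbb E_Ue^{q\psi}\;\mathbb E_Ue^{-q\psi}\ge\big(\mathbb E_Ue^{q\nabla_i\psi/2}\big)^2\ge\big(\tfrac12e^{-L^2}e^{q\tau/8}\big)^2,$$
and so $G_U(\psi)\ge\tau/8$. We conclude that
$$\tfrac18N^{-1/10}L^{-6}\le\operatorname{Inf}_U(\psi)\le L^4(L^2\sqrt N+1)/N.$$
This is false for large $N$. ∎

### 6.3 Coalitions of size $n/\log^2n$

**Theorem 8** *There is an absolute constant $C$ with the following property. For every $0<\varepsilon<1/2$ and all sufficiently large $n$, every election with $n$ voters has a coalition $S$ and a camp $b$ with*
$$|S|\le\frac{C\ln(1/\varepsilon)}\varepsilon\cdot\frac n{\ln^2n},\qquad\operatorname{err}_T(S,b)\le\varepsilon\quad\text{for }T=\big\lceil\exp((\ln n)^{61})\big\rceil.$$
*For fixed $\varepsilon\le1/4$, the order $n/\ln^2n$ cannot be improved, even if GUESS is replaced by an algorithm with unlimited time.*

**Proof**: Take $N=nB$, $q=(\ln N)^{60}$, and $\gamma=\varepsilon\ln^2n/(3\cdot10^7n)$. Let $h:X\to[0,1]$ be nondecreasing and satisfy (1).

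A set $U$ of bits belongs to at most $|U|$ voters. By (F3), $\operatorname{Inf}_U(h)\le2\gamma|U|\le L^4|U|/N$, so Theorem 7 applies.

Fourier expansion gives $\mathcal E_{(i)}(g)\le B\,\mathbb E\operatorname{Var}_i(g)$ for every $g$. Theorem 2 therefore gives
$$\mathcal E(h)=\sum_i\big(\mathcal E_{(i)}(h_i^1)+\mathcal E_{(i)}(h_i^0)\big)\le n(4\gamma+4\gamma B/q)\le8\gamma n.$$
By Theorem 7, $\operatorname{Var}h\le\max\{1/L,\ 144000\gamma n/L^2\}\le\varepsilon/200$ for large $n$. Since $T\ge r^2e^q$ for large $n$, Theorem 1 gives the coalition.

Against the Ajtai–Linial protocol of Section 3, a coalition $S$ obtains a given camp with probability at most $1/2+o(1)+O(|S|\log^2n/n)$, whatever it computes. This proves optimality. ∎

## 7 Conclusions

Tweaking a protocol can make manipulation extremely hard in the worst case. We showed that no deterministic one-shot protocol can turn such hardness into protection against all small coalitions when votes are independent. Random guessing lets $O(n/\log n)$ voters decide between two camps in polynomial time, and $O(n/\log^2n)$ voters in quasi-polynomial time. The second size matches what can be withstood with no computational assumption at all.

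We have not shown that polynomial time suffices for $O(n/\log^2n)$ voters. By Theorem 4, that would require an algorithm other than GUESS. We also prove that the coalition exists without giving a procedure to identify it, although no such procedure is needed for anonymous protocols with identically distributed votes.

The results also show where a designer can still look for protection. The protocol might be slower to run than the coalition can afford. It might also collect votes over several rounds, as interleaved prerounds do; with enough rounds, even coalitions of linear size can be withstood [Alon and Naor, 1993].

## References

[Ajtai and Linial, 1993] M. Ajtai and N. Linial. The influence of large coalitions. *Combinatorica*, 13(2):129–145, 1993.

[Alon and Naor, 1993] N. Alon and M. Naor. Coin-flipping games immune against linear-sized coalitions. *SIAM Journal on Computing*, 22(2), 1993.

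[Bartholdi *et al.*, 1989] J. Bartholdi, C. Tovey, and M. Trick. The computational difficulty of manipulating an election. *Social Choice and Welfare*, 6(3):227–241, 1989.

[Ben-Or and Linial, 1985] M. Ben-Or and N. Linial. Collective coin flipping, robust voting schemes and minima of Banzhaf values. FOCS, 1985.

[Bourgain *et al.*, 1992] J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson, and N. Linial. The influence of variables in product spaces. *Israel Journal of Mathematics*, 77:55–64, 1992.

[Chattopadhyay and Gurumukhani, 2026] E. Chattopadhyay and M. Gurumukhani. A resolution of Friedgut's conjecture on influential coalitions. arXiv:2609.16401, 2026.

[Conitzer and Sandholm, 2002] V. Conitzer and T. Sandholm. Complexity of manipulating elections with few candidates. AAAI, 2002.

[Conitzer and Sandholm, 2003] V. Conitzer and T. Sandholm. Universal voting protocol tweaks to make manipulation hard. IJCAI, 2003.

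[Conitzer and Sandholm, 2006] V. Conitzer and T. Sandholm. Nonexistence of voting rules that are usually hard to manipulate. AAAI, 2006.

[Eldan *et al.*, 2023] R. Eldan, A. Wigderson, and P. Wu. An optimal "it ain't over till it's over" theorem. STOC, 2023.

[Elkind and Lipmaa, 2005] E. Elkind and H. Lipmaa. Small coalitions cannot manipulate voting. Financial Cryptography, 2005.

[Etesami *et al.*, 2020] O. Etesami, S. Mahloujifar, and M. Mahmoody. Computational concentration of measure: Optimal bounds, reductions, and more. SODA, 2020.

[Filmus *et al.*, 2019] Y. Filmus, L. Hambardzumyan, H. Hatami, P. Hatami, and D. Zuckerman. Biasing Boolean functions and collective coin-flipping protocols over arbitrary product distributions. arXiv:1902.07426, 2019.

[Friedgut, 2026] E. Friedgut. Small influential coalitions in $[0,1]^n$ via the junta theorem. arXiv:2610.03086, 2026.

[Friedgut *et al.*, 2011] E. Friedgut, G. Kalai, N. Keller, and N. Nisan. A quantitative version of the Gibbard-Satterthwaite theorem for three alternatives. *SIAM Journal on Computing*, 40(3), 2011.

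[Gibbard, 1973] A. Gibbard. Manipulation of voting schemes: A general result. *Econometrica*, 41, 1973.

[Ivanov and Viola, 2024] P. Ivanov and E. Viola. Resilient functions: Optimized, simplified, and generalized. arXiv:2406.19467, 2024.

[Kahn *et al.*, 1988] J. Kahn, G. Kalai, and N. Linial. The influence of variables on Boolean functions. FOCS, pages 68–80, 1988.

[Keevash *et al.*, 2024] P. Keevash, N. Lifshitz, E. Long, and D. Minzer. Hypercontractivity for global functions and sharp thresholds. *Journal of the American Mathematical Society*, 37, 2024.

[Mahloujifar *et al.*, 2019] S. Mahloujifar, M. Mahmoody, and A. Mohammed. Universal multi-party poisoning attacks. ICML, 2019.

[Mossel and Rácz, 2015] E. Mossel and M. Rácz. A quantitative Gibbard-Satterthwaite theorem without neutrality. *Combinatorica*, 35, 2015.

[Mossel *et al.*, 2010] E. Mossel, R. O'Donnell, and K. Oleszkiewicz. Noise stability of functions with low influences: Invariance and optimality. *Annals of Mathematics*, 171, 2010.

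[O'Donnell, 2014] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[Perelman, 2002] G. Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159, 2002.

[Satterthwaite, 1975] M. Satterthwaite. Strategy-proofness and Arrow's conditions. *Journal of Economic Theory*, 10:187–217, 1975.

[Talagrand, 1994] M. Talagrand. On Russo's approximate zero-one law. *Annals of Probability*, 22:1576–1587, 1994.

[Xia and Conitzer, 2008] L. Xia and V. Conitzer. Generalized scoring rules and the frequency of coalitional manipulability. EC, 2008.
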